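\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lb}{\overline{\Lambda}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cet}{c_{\mathrm{et}}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\sn}{sp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sq}{Sq}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Square Class Formula]{Square Class Formula for Symplectic $L$-functions in Higher Dimensions}
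\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abdurrahman and Venkatesh have expressed the central value of a symplectic $L$-function on a curve over a finite field, modulo squares, by an \'etale Chern class. We derive such a formula for smooth projective varieties of every odd dimension. The proof combines the Fourier transform with a doubling construction resembling the one behind Vertman's gluing formula for refined analytic torsion.
\end{abstract}

\maketitle

\section{Introduction}

The central value of an $L$-function of symplectic type is often a square, and it is natural to ask for the obstruction. For a symplectic local system $V$ on a smooth projective curve over a finite field, Abdurrahman and Venkatesh [AV] identified the obstruction as the integral of a characteristic class $\cet(V)$ of degree three. They proved this under restrictions on the monodromy and on the finite fields involved.

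Their argument runs through the Reidemeister torsion of three-manifolds and the irreducibility of a moduli space of curves. It does not extend to varieties of higher dimension, which in general do not even lift to characteristic zero. Discussing the topological form of their result, they regard a cohomological formula as probably special to low dimensions [AV, Section 1.3]. To our knowledge no formula for the central value has been known beyond curves.

We show that there is one in every odd dimension $d$. If $X$ is smooth and projective of dimension $d$ over a field with $q$ elements, $q$ odd, then
\begin{equation}\label{intro}
L(X,V,q^{-d/2})\equiv\int_X c_{d-1}(\Omega^1_X)\cup\cet(V)\qquad\text{modulo squares.}
\end{equation}
The precise statements, which also cover vanishing central values, are Theorem \ref{main} and Corollary \ref{central}. There is no condition on the monodromy or on liftability.

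Two steps of our proof have counterparts in the gluing formula of B. Vertman [Ve]. On a manifold with boundary, duality exchanges the minimal and the maximal extension of the de Rham complex. Vertman works with their direct sum, on which the chirality operator acts antidiagonally. He controls the effect of cutting along a hypersurface by showing that the two resulting long exact sequences are dual to each other. We use the second device in \'etale cohomology, and our doubling resembles the first.

The proof has three steps. First we remove a hypersurface from $X$ and twist $V$ by an exponential sheaf depending on a parameter $t$ in a plane. Duality exchanges $t$ and $-t$. As $t$ tends to zero, the minimal and maximal extensions across the hypersurface appear, and a splitting formula recovers the spinor norm of Frobenius.

Secondly we add the twisted cohomology to its dual. With the antidiagonal pairing this is a quadratic bundle on the space of pairs $\pm t$. We show that the spinor norm is a coefficient of its fourth Stiefel--Whitney class. Quadratic reciprocity enters at this point.

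Finally we compute the same class as $t$ tends to infinity. There the bundle localizes on a curve of critical points, which represents $c_{d-1}(\Omega^1_X)$ modulo two.

Formula \eqref{intro} is a secondary analogue of the formula of S. Saito [Sa1], which expresses the determinant of Frobenius through $c_d(\Omega^1_X)$; see [Sa2] and [UYZ] for extensions to ramified sheaves. The comparison of $t=0$ with $t=\infty$ is Laumon's method of stationary phase [La]. The principle that real $K$-theory can be recovered over a sphere with the antipodal involution is due to Atiyah [At], and it was applied to singularities of vector fields in [AD].

We rely neither on the arithmetic nor on the topological theorem of [AV]. For $d=1$ our formula specializes to theirs, and our concern is the case $d\geq3$. We do not treat characteristic two, ramified sheaves, or orthogonal sheaves on varieties of even dimension.

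\section{Setup for the Square Class Formula}

Let $k$ be a finite field with $q$ elements and of characteristic $p\neq2$. Let $\Lambda$ be a finite field of characteristic $\ell\neq2,p$. As in [AV] we assume that $q$ is a square in $\Lambda$ and fix $\sqrt q\in\Lambda$. Let $\nu$ be the $\Lambda$-sheaf of rank one on $\Spec k$ on which the geometric Frobenius $\Fr$ acts by $-1/\sqrt q$, and fix an isomorphism $\nu^{2}\cong\Lambda(1)$. We identify $\Lambda^\times/\Lambda^{\times2}$ with $\F_2$ and write it additively. Cohomology without specified coefficients has coefficients in $\F_2$.

A \emph{symplectic sheaf} is a lisse $\Lambda$-sheaf $V$ of constant rank $2r$ with a perfect alternating pairing $V\otimes V\to\Lambda$. We write $V_0$ for the constant one and put $G=\mathrm{Sp}_{2r}(\Lambda)$.

Let $Q$ be a nondegenerate symmetric bilinear space over $\Lambda$, with discriminant $\disc Q\in\F_2$. The homomorphisms $\sn,\sgn:\mathrm O(Q)\to\F_2$ send the reflection in a vector $v$ to the square class of $\langle v,v\rangle$ and to $1$, respectively. The first is the spinor norm. Multiplying the form by a non-square changes $\sn$ to $\sn+\sgn$.

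For a finite-dimensional $\Lambda$-representation $E$ of $\Gal(\bar k/k)$, let $\det E\in\F_2$ be the square class of the determinant of $\Fr$. We call $E=\bigoplus E^i$ \emph{self-dual} if it carries invariant perfect pairings $E^i\times E^{-i}\to\Lambda$, symmetric for $i=0$. In this case we put
\begin{equation}\label{graded}
\sn(E):=\sn(\Fr|E^0)+\sum_{i<0}\det E^i .
\end{equation}
Let $X$ be smooth and projective over $k$, of pure odd dimension $d$, with a symplectic sheaf $V$. By Poincar\'e duality the spaces $E^i=H^{d+i}(X_{\bar k},V\otimes\nu^d)$ form a self-dual representation. We define
$$\sn(X,V):=\sn(E).$$
Overall signs in the duality pairings amount to rescaling the form on $V$. They will not matter, since we treat all forms.

Next we fix the characteristic classes. Put $W=\Gal(\Lb/\Lambda)$ and let $BW$ be its classifying topos. We write
$$H^*(\Spec k)=\F_2[\phi]/(\phi^2),\qquad H^*(BW)=\F_2[\omega]/(\omega^2).$$
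On any topos over $BW$ the field $\Lb$ defines a sheaf of rings. A locally free module of finite rank over it will be called a \emph{bundle}. By Galois descent, bundles on $Y\times BW$ are the same as lisse $\Lambda$-sheaves on $Y$.

If $\mathbf H$ is a linear algebraic group over $\Lambda$, every $\mathbf H(\Lb)$-torsor pulls back the classes in the \'etale cohomology of $B\mathbf H$. Hence bundles have Chern classes $c_i$ modulo two, and quadratic bundles have Stiefel--Whitney classes $w_i$. We use the standard descriptions
$$H^*(B\mathrm O_n)=H^*(BW)[w_1,\dots,w_n],\qquad H^*(B\mathrm{Sp}_{2r})=H^*(BW)[c_2,c_4,\dots,c_{2r}].$$
The first ring injects into the cohomology of the diagonal subgroup, where the $w_i$ become elementary symmetric functions, see [Ja] and [EKV]. The total class $w$ is multiplicative in orthogonal sums. In rank one $w_1$ is additive in tensor products, and $w_1\langle c\rangle$ is the Kummer class of $c\in\Lambda^\times$.

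For a lisse $\Lambda$-sheaf $V$ on $Y$ we have $c_2(V)\in H^4(Y)\oplus H^3(Y)\,\omega$. The coefficient of $\omega$ is the class
$$\cet(V)\in H^3(Y)$$
of [AV]. It does not involve the symplectic form. We write $\int_X:H^{2d+1}(X)\to\F_2$ for the trace map.

The following lemma is a case of Fr\"ohlich's formula [Fr].

\begin{lemma}\label{froehlich}
For an orthogonal representation $Q$ of $\Gal(\bar k/k)$ over $\Lambda$ we have
$$w_1(Q)=\sgn(\Fr)\,\phi+\disc(Q)\,\omega,\qquad w_2(Q)=\bigl(\sn(\Fr)+\sgn(\Fr)\disc(Q)\bigr)\phi\omega .$$
\end{lemma}

\begin{proof}
The first formula concerns the determinant line and is clear. For the second, the component of $w_2$ in $H^1(\mathrm O(Q))\,\omega$ is a homomorphism $\mathrm O(Q)\to\F_2$. We evaluate it on the reflection in $v$. Applying the Whitney formula to $Q=\Lambda v\perp v^\perp$ gives $\disc(v^\perp)$, which is the sum of $\disc Q$ and the class of $\langle v,v\rangle$. Since reflections generate $\mathrm O(Q)$, the claim follows.
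\end{proof}

\begin{lemma}\label{tensor}
Let $V$ and $M$ be symplectic bundles, $M$ of rank two. Then
$$w(V\otimes M)+w(V_0\otimes M)=c_2(V)+\text{terms of degree at least five}.$$
\end{lemma}

\begin{proof}
The left side is a universal class on $B\mathrm{Sp}_{2r}\times B\mathrm{SL}_2$ which vanishes for trivial $V$. Hence it starts with a multiple of $c_2(V)$. To find the coefficient we work over $\Lb$, take $M$ trivial and restrict to a maximal torus, where $V$ has Chern roots $\pm x_i$. The hyperbolic plane on a line with first Chern class $x$ has total class $1+x$. Therefore $w(V\otimes M)=\prod(1+x_i)^2=c(V)$, and the coefficient is one.
\end{proof}

We shall also use two standard facts on nearby cycles over a trait of characteristic $p$.
\begin{enumerate}
\item[(N1)] Nearby cycles preserve perversity and commute with smooth pull-back, proper push-forward and duality, compatibly with the pairings [Il2, Section 4].
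\item[(N2)] At an ordinary quadratic singularity of a fibre of dimension $n$, the vanishing cycles of the constant sheaf have rank one and lie in degree $n$. Inertia acts on them tamely, and trivially if $n$ is odd [SGA7, XV].
\end{enumerate}

\section{Poincar\'e Duality and Long Exact Sequences}

This section is the algebraic counterpart of the comparison of long exact sequences in [Ve].

\begin{lemma}\label{reduction}
Let $E$ be a self-dual representation.
\begin{enumerate}
\item[(a)] If $I\subset E^0$ is an invariant isotropic subspace, then $\sn(E^0)=\det I+\sn(I^\perp/I)$.
\item[(b)] If $\partial$ is an invariant differential of degree one on $E$ which agrees with its adjoint up to signs, then $\sn(H^*(E,\partial))=\sn(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The unipotent radical of the stabilizer of $I$ has odd order, so $\sn$ is trivial on it. On the Levi factor $\mathrm{GL}(I)\times\mathrm O(I^\perp/I)$ the spinor norm is the sum of the determinant and the spinor norm.

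(b) Let $I^i\subset E^i$ be the image of $\partial$. Then $H^0=(I^0)^\perp/I^0$, so (a) gives $\sn(E^0)=\sn(H^0)+\det I^0$. For $i<0$ we have $\det E^i=\det H^i+\det I^i+\det I^{i+1}$. In the sum \eqref{graded} each $\det I^i$ thus occurs twice.
\end{proof}

The sheaf $V_0$ is the sum of two constant Lagrangian subsheaves, and $\Fr$ preserves an alternating form on $H^d(X_{\bar k},\nu^d)$. Hence part (a) gives
\begin{equation}\label{constant}
\sn(X,V_0)=0 .
\end{equation}

\begin{prop}\label{splitting-general}
Let $P$ be a perverse $\Lambda$-sheaf on a proper $k$-variety with a symmetric self-duality. Let $N\subset P$ be an isotropic subobject and $\overline P=N^\perp/N$. Then the geometric cohomology groups satisfy
$$\sn(H^*(P))=\sn(H^*(\overline P))+\det H^*(N).$$
\end{prop}

\begin{proof}
Duality preserves the filtration $N\subset N^\perp\subset P$. It exchanges the long exact sequences of
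$$0\to N\to N^\perp\to\overline P\to0\qquad\text{and}\qquad0\to\overline P\to P/N\to P/N^\perp\to0 .$$
Consequently every page of the spectral sequence of the filtration, graded by total degree, is self-dual, and its differential agrees with its adjoint up to signs. The first page is the orthogonal sum of $H^*(\overline P)$ and the hyperbolic space on $H^*(N)$. Its invariant is the right side of the claim. By Lemma \ref{reduction}(b) all pages have the same invariant. By Lemma \ref{reduction}(a) the invariant of the last page is $\sn(H^*(P))$.
\end{proof}

\section{Fourier Transform along a Net of Hypersurfaces}\label{net}

The quantities $\sn(X,V)$ and $\int_Xc_{d-1}(\Omega^1_X)\cet(V)$ do not change if $k$ or $\Lambda$ is replaced by an extension of odd degree. We may therefore assume that $k$ is large, and that the order of $|\Lambda|$ in $\F_p^\times$ is a power of two.

Let $L$ be a sufficiently high \emph{even} power of a very ample line bundle on $X$. Thus $c_1(L)=0$ in $H^2(X)$.

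\begin{lemma}\label{general}
For large $k$ there are sections $s_0,s_1,s_2$ of $L$ such that
\begin{enumerate}
\item[(i)] $D=\{s_0=0\}$ is smooth, and $s_0,s_1$ span a Lefschetz pencil on $X$;
\item[(ii)] $s_1,s_2$ span a Lefschetz pencil on $D$ (for $d=1$: they have no common zero on $D$);
\item[(iii)] every member of the net spanned by $s_0,s_1,s_2$ has only finitely many singular points.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditions (i) and (ii) hold for a general triple by [SGA7, XVII]. The pairs consisting of a member of $|L|$ and one of its singular points form a projective bundle over $X$, of total dimension $\dim|L|-1$. Since $L$ separates $2$-jets, the pairs with degenerate Hessian form a nowhere dense closed subset. A non-isolated singular point is degenerate. Hence the members with infinitely many singular points have codimension at least three in $|L|$, and a general net avoids them.
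\end{proof}

Let $\Pi\cong\PP^1$ be the space of lines in $\langle s_1,s_2\rangle$. Denote by $S\to\Pi$ the tautological line bundle, by $U$ its dual, and by $\overline S,\overline U$ their completions to $\PP^1$-bundles. A local generator $s_b$ of $S$, $b\in\Pi$, gives dual fibre coordinates $t$ on $S$ and $u$ on $U$. The equation $s_b=us_0$ defines
$$\cX\subset X\times\overline U,\qquad f:\cX\to\overline U .$$
The fibres of $f$ are the members of the net, and over $u=\infty$ the fibre is $D$.

We write $X_b$ for the fibre of $\cX\to\Pi$ and put $B_b=D\cap\{s_b=0\}$. Let $Z\subset\Pi$ be the finite set where $s_b|_D$ does not vanish transversally. For $b\notin Z$ the variety $X_b$ is the blow-up of $X$ along the smooth subvariety $B_b$.

For $b\in Z$ the singular points of $X_b$ lie over the singular points of $B_b$, at finite values of $u$. Near such a point choose coordinates $z_1=s_0$ and $z'$ on $X$. After a change of the coordinate $u$, the quadratic part of the equation is $uz_1-h_0(z')$, where $h_0$ is nondegenerate by (ii). So these are ordinary quadratic singularities of a fibre of odd dimension $d$.

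Let $C\subset X\times\PP^2$ be the zero scheme of the first jet of the universal section of the net. This jet is a section of $J^1L\boxtimes\mathcal O(1)$, a bundle of rank $d+1$. Since $D$ is smooth, $C$ lies in $\cX$ and avoids $u=\infty$. It is the locus where $f$ is not smooth.

By (iii) the projection
$$\pi:C\to\Pi$$
is finite. Hence $C$ is a local complete intersection curve and $\pi$ is flat. By (i) it is generically \'etale. The image of the cycle $C$ in $X$ has class $c_{d-1}(J^1L)$. Since $c(J^1L)=c(\Omega_X^1\otimes L)c(L)$ and $c_1(L)$ vanishes modulo two, we obtain
\begin{equation}\label{polar}
\int_C\cet(V)=\int_Xc_{d-1}(\Omega^1_X)\cup\cet(V).
\end{equation}

Fix a nontrivial character $\psi:\F_p\to\Lb^\times$. Let $\cL$ be the Artin--Schreier sheaf $\cL_\psi(tu)$ on $S\times_\Pi U$, extended by zero to $\overline S\times_\Pi\overline U$. The group $\F_p^\times$ acts on the covering $y^p-y=tu$ by scaling $y$ and $t$. This has two consequences.

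First, for the involution $\iota(t)=-t$ there is a symmetric pairing $\cL\otimes\iota^*\cL\to\Lb$. Secondly, $\cL$ is semilinearly $W$-equivariant, if $W$ acts on $t$ through a character $\chi:W\to\F_p^\times$ sending the Frobenius of $\Lambda$ to $|\Lambda|^{\pm1}$. The pairing is $W$-equivariant. We put
$$\Gamma=\{\pm1\}\times W.$$
This group acts on $S$ by scalars of $2$-power order, and trivially on $\cX$.

\begin{lemma}\label{acyclic}
The sheaf $\cL$ is universally locally acyclic over $\overline S$ at all points with $t\neq0$.
\end{lemma}

\begin{proof}
Locally on $\Pi$ the sheaf is pulled back from $\PP^1\times\PP^1$. For $t\neq0,\infty$ the substitution $u\mapsto tu$ makes it independent of $t$. At $t=\infty$, $u\neq\infty$ the statement is [KL, Th\'eor\`eme 2.4.4]. Thus the nearby cycles at $t=\infty$ are supported at $u=\infty$. Their stalk there is $R\Gamma_c(\mathbb A^1,\cL_\psi(tu))$, which vanishes. Local acyclicity is universal by a theorem of Gabber [LZ, Corollary 6.6].
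\end{proof}

Let $\mathrm{pr}:\cX\times_\Pi\overline S\to\overline S$ be the projection. Let $S^\circ\subset S$ be the complement of the zero section and of the fibres over $Z$. We define
$$\cF(V):=R\mathrm{pr}_*\bigl(V\otimes\nu^d\otimes f^*\cL\bigr)[d]\,\big|_{S^\circ}.$$

\begin{prop}\label{lisse}
The complex $\cF(V)$ is a lisse $W$-equivariant sheaf in degree zero. It carries a perfect symmetric pairing $\cF(V)\otimes\iota^*\cF(V)\to\Lb$. The inertia groups along the fibres over $Z$ act through groups of order dividing $\ell$.
\end{prop}

\begin{proof}
Let $t\neq0,\infty$. Near $u=\infty$ the map $f$ is smooth, so $V\otimes f^*\cL$ is locally acyclic there by Lemma \ref{acyclic}. Elsewhere this sheaf is lisse. Hence local acyclicity fails only at the singular points of the $X_b$, $b\in Z$, and the cohomology sheaves are lisse on $S^\circ$.

Since $\cL_\psi$ is totally wild at infinity, the extensions $j_!$ and $Rj_*$ across $u=\infty$ agree. So Poincar\'e duality pairs the fibres at $t$ and $-t$ perfectly. The set $X_b\setminus f^{-1}(\infty)$ is the union of $X\setminus D$ and $B_b\times\mathbb A^1$, and the second part contributes nothing to the cohomology. As $X\setminus D$ is affine, the cohomology vanishes below degree $d$, and by duality also above. The pairing is symmetric because $d$ is odd and $V$ is symplectic.

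Along a fibre over $Z$, inertia acts trivially on the vanishing cycles by (N2). It therefore acts trivially on a subspace of the stalk of $\cF(V)$ and on the quotient. Its image is an elementary abelian $\ell$-group, hence tame and cyclic.
\end{proof}

\section{Splitting Formula for the Spinor Norm}

We now let $t$ tend to zero. Put $t=\tau^\ell$. Elements of $2$-power order in $\F_p^\times$ have unique $\ell$-th roots of $2$-power order, so the action of $\Gamma$ lifts to the $\tau$-line.

Suppose that the pull-back of $\cF(V)$ to the $\tau$-line over a point $b\in\Pi(k)\setminus Z$ extends across $\tau=0$. Since $\Gamma$ fixes the origin, the stalk there descends to an orthogonal representation $\cQ_b(V)$ of $\Gal(\bar k/k)$ over $\Lambda$.

\begin{prop}\label{splitting}
For every point $b\notin Z$, closed or not, inertia at $t=0$ acts on $\cF(V)|_{S_b}$ through a group of order dividing $\ell$. If $b$ is rational, then $\cQ_b(V)$ is defined and
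$$\sn(\cQ_b(V))=\sn(X_b,V).$$
\end{prop}

\begin{proof}
Let $\Xi$ denote the nearby cycles of $\cL[1]$ on $\overline U_b=\PP^1$ at $t=0$. It is perverse and equals $\Lb[1]$ on $\mathbb A^1$. Its cohomology on $\PP^1$ vanishes, so its stalk at infinity is $R\Gamma_c(\mathbb A^1,\Lb)[2]=\Lb(-1)$. (This is the maximal extension of [Be].)

Put $V'=V\otimes\nu^d$, and let $j$ be the inclusion of the complement of $D=f^{-1}(\infty)$ in $X_b$. Let $P$ be the nearby cycles of $V'\otimes f^*\cL[d]$ on $X_b$. The map $f$ is smooth near $D$, and away from $D$ the sheaf is lisse. Hence $P=V'\otimes f^*\Xi[d-1]$, and there is an exact sequence of perverse sheaves
\begin{equation}\label{minimal}
0\to j_!V'[d]\to P\to V'|_D(-1)[d-1]\to0 .
\end{equation}
Inertia acts trivially on both ends. It thus acts on $P$ through an elementary abelian $\ell$-group, which must be cyclic. Since $H^0(P)$ is the nearby stalk of $\cF(V)$, this proves the first claim.

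Let $b$ be rational. Over the $\tau$-line inertia acts trivially on $P$. So $P$ descends to a perverse $\Lambda$-sheaf on $X_b$. The involution $\iota$ identifies the nearby cycles of $\cL$ and $\iota^*\cL$. By (N1) we obtain a symmetric self-duality of $P$, and $H^*(P)=\cQ_b(V)$ with its pairing.

The dual of the inclusion in \eqref{minimal} is a surjection $P\to Rj_*V'[d]$. The composite of the two is the natural map from $j_!$ to $Rj_*$. Its kernel
$$N=V'|_D[d-1]$$
is orthogonal to $j_!V'[d]$. It has the same length as the quotient in \eqref{minimal}. Hence $N^\perp=j_!V'[d]$, and $N^\perp/N=V'[d]$ with the Poincar\'e pairing. Proposition \ref{splitting-general} gives
$$\sn(\cQ_b(V))=\sn(X_b,V)+\det H^*(D_{\bar k},V\otimes\nu^d).$$
Since $D$ has even dimension, Poincar\'e duality on $H^*(D_{\bar k},V\otimes\nu^{d-1})$ is alternating in the middle degree. So this space has even dimension and $\Fr$ has determinant one on it. The remaining twist by $\nu$ multiplies the determinant by a square.
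\end{proof}

\section{Stiefel--Whitney Classes of the Doubled Bundle}

Let $\widehat S\to S$ be the stack of $\ell$-th roots of the zero section and of the fibres over $Z$. It is smooth, and it has the same cohomology with coefficients in $\F_2$ as $S$, since $\ell$ is odd. The group $\Gamma$ acts on $\widehat S$ by scaling $\tau$. It acts trivially on the closed substack $\Pi_0=\{\tau=0\}$.

By Propositions \ref{lisse} and \ref{splitting}, Abhyankar's lemma and purity, $\cF(V)$ extends to a lisse sheaf on $\widehat S$. The pairing and the $W$-structure extend with it. The restriction to $\Pi_0$ descends to a lisse $\Lambda$-sheaf $\cQ(V)$ with a symmetric form, whose stalks are the spaces $\cQ_b(V)$.

The sheaf $\cF(V)$ is not self-dual. Much as in [Ve], we pass to the double
$$\cE(V):=\cF(V)\oplus\iota^*\cF(V)$$
with the antidiagonal pairing, and let $-1\in\Gamma$ exchange the summands. This is a quadratic bundle on $[\widehat S/\Gamma]$. We study its classes on
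$$\cT:=[T/\Gamma],\qquad T:=\widehat S\setminus\Pi_0 .$$

We have $H^*(\Pi)=\F_2[\phi,h]/(\phi^2,h^2)$ with $h=c_1(S)$. Let $a$ be the generator of $H^1(\{\pm1\})$. Let $\epsilon\in H^1(\Spec k)$ and $\epsilon'\in H^1(BW)$ be the Kummer classes of $-1$.

\begin{lemma}\label{ring}
The ring $H^*(\cT)$ is a free $H^*(\Pi)$-module with basis $1,a,\omega,a\omega$, and
$$a^2=\epsilon a+h+\epsilon\epsilon'.$$
\end{lemma}

\begin{proof}
The four classes form a basis of the cohomology of each geometric fibre $[\mathbb G_m/\Gamma]$. This gives the first statement.

The tautological section trivializes on $\cT$ the tensor product of $S$ with the characters $\pm1$ and $\chi^{\pm1}$ of $\Gamma$. The first Chern class of the sign character is the Bockstein of $a$ for $\mu_2\to\mu_4\to\mu_2$, which is $a^2+\epsilon a$. That of $\chi$ is $\phi\omega$ if $|\Lambda|$ is a non-square in $k$, and zero otherwise. It remains to identify this class with $\epsilon\epsilon'$.

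Write $q=p^i$ and $|\Lambda|=\ell^j$. If $ij$ is even, both classes vanish. If $ij$ is odd, then $p$ is a square modulo $\ell$, because $q$ is a square in $\Lambda$. By quadratic reciprocity $\ell$ is then a non-square modulo $p$ exactly when $p\equiv\ell\equiv3$ modulo $4$. This is the condition $\epsilon\epsilon'\neq0$.
\end{proof}

\begin{prop}\label{zero}
Suppose that $\cE(V)$ and $\cE(V_0)$ have the same rank, and the same class $w_2$ in $H^2(\cT)$. Then for $b\in\Pi(k)\setminus Z$ we have in $H^4(\cT)$
$$w_4(\cE(V))+w_4(\cE(V_0))=\sn(X_b,V)\,h\phi\omega .$$
\end{prop}

\begin{proof}
Restriction identifies $H^*([\widehat S/\Gamma])$ with
$$H^*(\Pi_0\times B\Gamma)=H^*(\Pi\times BW)[a].$$
So we may compute the classes on $\Pi_0$ and then map them to $H^*(\cT)$. On $\Pi_0$ the bundle $\cE$ is $\cQ\oplus\cQ$ with the antidiagonal form and the exchange action. It is the orthogonal sum of $\cQ\otimes\langle2\rangle$ and of $\cQ\otimes\langle-2\rangle$ twisted by the sign character.

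Let $z_1,\dots,z_n$ be the formal roots of $w(\cQ\otimes\langle2\rangle)$, and let $v_i$ be their elementary symmetric functions. With $a'=a+\epsilon'$ we get
$$w(\cE)=\prod_i(1+z_i)(1+z_i+a')=\sum_j(1+a')^{n-j}\gamma_j ,$$
where $\gamma_j$ is the $j$-th elementary symmetric function of the $z_i^2+a'z_i$. Since $a'^2=a^2$, this means
\begin{align*}
\gamma_1&=v_1^2+a'v_1, & w_2(\cE)&=\tbinom n2a^2+\gamma_1,\\
\gamma_2&=v_2^2+a'\Sq^1v_2+a^2v_2, & w_4(\cE)&=\tbinom n4a^4+\tbinom{n-1}2a^2\gamma_1+\gamma_2 .
\end{align*}

Write $\delta$ for the difference of the values at $V$ and $V_0$. By assumption $\delta\gamma_1=0$ in $H^2(\cT)$. The coefficient of $a$ gives $\delta v_1=0$. Moreover $\delta w_4=\delta\gamma_2$. We write
$$\delta v_2=\alpha h+\sigma\phi\omega,\qquad\alpha,\sigma\in\F_2 .$$
Then $(\delta v_2)^2=0$. Since $h$ lifts to a class with coefficients in $\mu_4$, we have $\Sq^1h=\epsilon h$, and hence $\Sq^1\delta v_2=\alpha\epsilon h$. Lemma \ref{ring} now yields
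$$\delta w_4=(a+\epsilon')\,\alpha\epsilon h+(\epsilon a+h+\epsilon\epsilon')(\alpha h+\sigma\phi\omega)=\sigma h\phi\omega .$$

To find $\sigma$ we restrict to the point of $\Pi_0$ over $b$. By Lemma \ref{froehlich} and $\delta v_1=0$, the representations $\cQ_b(V)$ and $\cQ_b(V_0)$ have the same discriminant and the same value of $\sgn(\Fr)$. The same lemma then gives $\sigma=\sn(\cQ_b(V))+\sn(\cQ_b(V_0))$. By Proposition \ref{splitting} and \eqref{constant} this is $\sn(X_b,V)$.
\end{proof}

\section{Localization on the Critical Curve}

We now let $t$ tend to infinity. Let $\Pi_\infty\subset\overline S$ be the section $t=\infty$. Let $\cY$ be its punctured tubular neighbourhood, that is, the oriented product of $\Pi_\infty$ and $T$ over $\overline S$, see [Il3, Section 1]. It comes with morphisms $\cY\to T$ and $\varpi:\cY\to\Pi$.

Its localization at a geometric point $b$ of $\Pi$ is $R_b\times_{\overline S}T$, where $R_b$ is the strict henselization of $\overline S$ at $(b,\infty)$. This is a connected normal stack, and its cohomology is that of a circle. The group $\Gamma$ acts on $\cY$, and we write $\varpi$ also for the morphism $[\cY/\Gamma]\to\Pi$. On stalks one sees that the classes $1,a,\omega,a\omega$ give an isomorphism
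\begin{equation}\label{hirsch}
R\varpi_*\F_2\cong\F_2\oplus\F_2[-1]^2\oplus\F_2[-2].
\end{equation}
By Lemma \ref{ring} the restriction $H^*(\cT)\to H^*([\cY/\Gamma])$ is therefore an isomorphism.

Let $\eta$ be a geometric generic point of $\Pi$.

\begin{lemma}\label{local}
Let $V_1,V_2$ be symplectic sheaves on $X$ and let $\Pi'\to\Pi$ be \'etale. Every isometry between the pull-backs of $V_1,V_2$ to $C\times_\Pi\Pi'$ induces a $\Gamma$-equivariant isometry $\cE(V_1)\cong\cE(V_2)$ on $\cY\times_\Pi\Pi'$. This is compatible with composition and with change of $\Pi'$.

Over $\eta$ there is a functorial orthogonal decomposition
\begin{equation}\label{phase}
\cE(V)=\bigoplus_{x\in C_\eta}V_x\otimes M_x ,
\end{equation}
where the $M_x$ are $\Gamma$-equivariant symplectic bundles of rank two, independent of $V$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the complex of nearby cycles of $\nu^d\otimes f^*\cL[d]$ for the morphism $\mathrm{pr}$, in the sense of [Il3, Section 1]. We restrict it to specializations from $S^\circ$ to $\Pi_\infty$. Outside $C$ the map $f$ is smooth, so $f^*\cL$ is locally acyclic there by Lemma \ref{acyclic}. It also vanishes at $t=\infty$. Hence $\Psi$ is supported on $C$.

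Nearby cycles commute with proper push-forward and with tensoring by a lisse sheaf. On the part of $\cY$ over $S^\circ$ we thus have
$$\cF(V)=\pi_*(V|_C\otimes\Psi).$$
The right side is a functor of $V|_C$, local on $\Pi$. The isomorphisms of lisse sheaves obtained from it extend over all of $\cY$ by normality.

Whether they are isometries can be checked over $\eta$, since the localizations of $\cY$ are connected. There the base is a trait. By (N1) we have $\cF(V)=\bigoplus_xV_x\otimes\Psi_x$ with $\Psi_x$ in degree zero. The pairing is the sum of the tensor products of the form on $V_x$ with perfect pairings $\Psi_x\otimes\iota^*\Psi_x\to\Lb$. This proves the first statement, and \eqref{phase} with $M_x=\Psi_x\oplus\iota^*\Psi_x$. The form on $M_x$ is alternating, because that on $V_x\otimes M_x$ is symmetric.

It remains to find the rank of $\Psi_x$. The critical points of $f$ on $X_\eta$ are nondegenerate. By the Morse lemma all $\Psi_x$ have the same rank. The complex $Rf_*V$ on $\overline U_\eta$ is lisse at infinity, and it is tame by (N2). The Grothendieck--Ogg--Shafarevich formula shows that $\cF(V)$ has rank $2r\,|C_\eta|$. Hence every $\Psi_x$ has rank one.
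\end{proof}

At special points of $\Pi$ the complex $\Psi$ is more complicated. The next lemma allows us to ignore these points. Consider the sheaf of groups $\cG=\pi_*G$ on $\Pi$ and its classifying topos $B\cG$. Let $\widetilde H^*(B\cG)$ be the kernel of the pull-back to $\Pi$ along the trivial torsor.

\begin{lemma}\label{connected}
We have $\widetilde H^i(B\cG)=0$ for $i\leq2$. Restriction to $\eta$ is an injection $\widetilde H^3(B\cG)\to H^3(G^{C_\eta})$.
\end{lemma}

\begin{proof}
Let $K$ be the reduced chain complex of the nerve of $\cG$ with coefficients in $\F_2$. It is a complex of sheaves on $\Pi$, and $\widetilde H^i(B\cG)=\Hom(K,\F_2[i])$ in the derived category. The stalks of its homology sheaves are the reduced homology groups of powers of $G$.

The abelianization and the Schur multiplier of $G$ are trivial, except that one of them has order three for $\mathrm{SL}_2(\F_3)$ and $\mathrm{SL}_2(\F_9)$, see [St]. So the homology sheaves of $K$ vanish in degrees at most two. This gives the first claim, and also $\widetilde H^3(B\cG)=\Hom(\mathcal H_3(K),\F_2)$. A morphism to a constant sheaf on $\Pi$ is determined by its generic stalk.
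\end{proof}

\begin{prop}\label{infinity}
The bundles $\cE(V)$ and $\cE(V_0)$ have the same rank, and the same class $w_2$ in $H^2(\cT)$. For some $y\in H^3(\Pi)$ we have
$$w_4(\cE(V))+w_4(\cE(V_0))=\Bigl(\int_C\cet(V)\Bigr)h\phi\omega+ya .$$
\end{prop}

\begin{proof}
It suffices to work on $[\cY/\Gamma]$. Since $\pi$ is finite, the direct image of the sheaf of isometries $V_0|_C\to V|_C$ is a $\cG$-torsor $\mathcal P$ on $\Pi$. By Lemma \ref{local}, the sheaf $\varpi^*\cG$ acts on $\cE(V_0)$ by isometries, and $\cE(V)$ is the twist of $\cE(V_0)$ by $\varpi^*\mathcal P$. In particular the ranks agree.

The action defines a quadratic bundle $\cE^u$ on $B(\varpi^*\cG)$. Its pull-backs along the trivial torsor and along $\varpi^*\mathcal P$ are $\cE(V_0)$ and $\cE(V)$. By \eqref{hirsch} and adjunction, $H^*(B(\varpi^*\cG))$ is free over $H^*(B\cG)$ with basis $1,a,\omega,a\omega$.

The coefficients of $w_i(\cE^u)+w_i(\cE(V_0))$ in this basis lie in $\widetilde H^*(B\cG)$. By Lemma \ref{connected} this class vanishes for $i=2$. For $i=4$ it has the form
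\begin{equation}\label{universal}
y_4+y_3\,a+y_3'\,\omega,\qquad y_4\in\widetilde H^4(B\cG),\quad y_3,y_3'\in\widetilde H^3(B\cG).
\end{equation}
Over $\eta$ we apply Lemma \ref{tensor} and the Whitney formula to \eqref{phase}. They show that \eqref{universal} restricts to $\sum_xc_2(V_x)$, where $V_x$ is now the standard representation of the factor of $G^{C_\eta}$ indexed by $x$. Hence $y_3'$ restricts to $\sum_x\cet(V_x)$.

On the other hand, the counit $\pi^*\cG\to G$ defines a symplectic sheaf $V^u$ on $B(\pi^*\cG)$. The trace of $\cet(V^u)$ along the finite flat map $\pi$ lies in $\widetilde H^3(B\cG)$ and has the same restriction to $\eta$. By Lemma \ref{connected} it equals $y_3'$.

We finally pull back along $\mathcal P$. Then $y_4$ maps to $H^4(\Pi)=0$. The class $y_3'$ maps to the trace of $\cet(V|_C)$ in $H^3(\Pi)$, which is $\bigl(\int_C\cet(V)\bigr)h\phi$.
\end{proof}

\section{Square Class Formula for Symplectic $L$-functions}

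Comparing the two computations of $w_4$ gives the main result.

\begin{thm}\label{main}\textup{[Square class formula]}
Let $k$ be a finite field with $q$ elements and of odd characteristic $p$. Let $\Lambda$ be a finite field of odd characteristic different from $p$, containing a square root of $q$. Let $X$ be a smooth projective variety over $k$ of pure odd dimension $d$, and let $V$ be a symplectic sheaf of $\Lambda$-vector spaces on $X$. Then
$$\sn(X,V)=\int_Xc_{d-1}(\Omega^1_X)\cup\cet(V)\qquad\text{in }\Lambda^\times/\Lambda^{\times2}.$$
\end{thm}

\begin{proof}
We argue by induction on $d$, for all symplectic sheaves at once. Make the reductions of Section \ref{net} and choose a net as in Lemma \ref{general}. Let $b\in\Pi(k)$ be the line spanned by $s_1$. By (i) it does not lie in $Z$.

Proposition \ref{infinity} verifies the hypothesis of Proposition \ref{zero}. We compare the coefficients of $h\phi\omega$ in the two propositions, using Lemma \ref{ring}. Together with \eqref{polar} this gives
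$$\sn(X_b,V)=\int_C\cet(V)=\int_Xc_{d-1}(\Omega^1_X)\cup\cet(V).$$
If $d=1$, then $X_b=X$ and the proof is complete.

Otherwise $X_b$ is the blow-up of $X$ along $B=B_b$, which is smooth of odd dimension $d-2$. Its cohomology is the orthogonal sum of $H^*(X_{\bar k},V)$ and $H^{*-2}(B_{\bar k},V)(-1)$. On the second summand the pairing is a scalar multiple of the Poincar\'e pairing of $B$. Hence
$$\sn(X_b,V)=\sn(X,V)+\sn(B,\widetilde V),$$
where $\widetilde V$ is $V|_B$ with a rescaled form. Since $c_1(L)=0$ modulo two, we have $c(\Omega^1_B)=c(\Omega^1_X)|_B$ in $H^*(B)$. By the induction hypothesis
$$\sn(B,\widetilde V)=\int_Bc_{d-3}(\Omega^1_B)\,\cet(V)=\int_Xc_1(L)^2\,c_{d-3}(\Omega^1_X)\,\cet(V)=0 .$$
This proves the theorem.
\end{proof}

Recall from [SGA4$\tfrac12$, Fonctions $L$ mod $\ell^n$] that the Euler product of $V$ is the rational function
$$L(X,V,t)=\prod_i\det\bigl(1-t\,\Fr\,|\,H^i(X_{\bar k},V)\bigr)^{(-1)^{i+1}} .$$

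\begin{cor}\label{central}\textup{[Central values]}
In the situation of Theorem \ref{main}, suppose that none of these determinants vanishes at $t=q^{-d/2}$. Then
$$L(X,V,q^{-d/2})=\int_Xc_{d-1}(\Omega^1_X)\cup\cet(V)\qquad\text{in }\Lambda^\times/\Lambda^{\times2}.$$
\end{cor}

\begin{proof}
Put $g=-q^{-d/2}\Fr$, the action of Frobenius after twisting by $\nu^d$. The factors of the central value are the $\det(1+g|H^i)$. For $i<d$, duality shows that the factors in degrees $i$ and $2d-i$ multiply to $\det(g|H^i)$ modulo squares.

In the middle degree we use the theorem of Zassenhaus [Za]: an isometry $g$ without the eigenvalue $-1$ has spinor norm $\det((1+g)/2)$. The dimension of $H^d$ has the parity of the Euler characteristic of $V$. By [Il1] this Euler characteristic is $2r$ times that of $X_{\bar k}$. So the power of $2$ is a square, and the square class of the central value is $\sn(X,V)$.
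\end{proof}

For instance, on an abelian variety of odd dimension at least three, every such central value is a square. In general $\sn(X,V)=\sn(Y,V)$ for any smooth projective curve $Y\to X$ whose class in $H^{2d-2}(X)$ is $c_{d-1}(\Omega^1_X)$.

\begin{cor}\textup{[Families]}
Let $B$ be a connected normal scheme of finite type over $\Z[1/2\ell]$, with a lisse $\Lambda$-sheaf $\nu$ such that $\nu^2\cong\Lambda(1)$. Let $g:X\to B$ be smooth and projective of pure odd relative dimension $d$, and let $V$ be a symplectic sheaf on $X$. Then the character of $\pi_1(B)$ attached by \eqref{graded} to the sheaves $R^{d+i}g_*V\otimes\nu^d$ is
$$g_*\bigl(c_{d-1}(\Omega^1_{X/B})\cup\cet(V)\bigr)\in H^1(B).$$
\end{cor}

\begin{proof}
Both characters commute with base change, so by Theorem \ref{main} they agree on the Frobenius element of every closed point. By the Chebotarev density theorem [Se] they are equal.
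\end{proof}

After spreading out, the last corollary also computes the spinor norm of the Galois action for varieties over number fields, whenever the mod $\ell$ cyclotomic character has a square root with values in $\Lambda^\times$.

\section{References}

\noindent [AD] M. F. Atiyah, J. L. Dupont, \emph{Vector fields with finite singularities}, Acta Math. 128, 1--40 (1972)
\\[2mm] [At] M. F. Atiyah, \emph{$K$-theory and reality}, Quart. J. Math. Oxford 17, 367--386 (1966)
\\[2mm] [AV] A. Abdurrahman, A. Venkatesh, \emph{Symplectic $L$-functions and symplectic Reidemeister torsion (mod squares)}, Invent. Math. 241, 717--839 (2025); section numbers refer to arXiv:2303.13436
\\[2mm] [Be] A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289, 42--51, Springer (1987)
\\[2mm] [EKV] H. Esnault, B. Kahn, E. Viehweg, \emph{Coverings with odd ramification and Stiefel--Whitney classes}, J. reine angew. Math. 441, 145--188 (1993)
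\\[2mm] [Fr] A. Fr\"ohlich, \emph{Orthogonal representations of Galois groups, Stiefel--Whitney classes and Hasse--Witt invariants}, J. reine angew. Math. 360, 84--123 (1985)
\\[2mm] [Il1] L. Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P. Deligne)}, Ast\'erisque 82--83, 161--172 (1981)
\\[2mm] [Il2] L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223, 9--57 (1994)
\\[2mm] [Il3] L. Illusie, \emph{Around the Thom--Sebastiani theorem}, with an appendix by W. Zheng, Manuscripta Math. 152, 61--125 (2017)
\\[2mm] [Ja] J. F. Jardine, \emph{Universal Hasse--Witt classes}, Contemp. Math. 83, 83--100 (1989)
\\[2mm] [KL] N. Katz, G. Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985)
\\[2mm] [La] G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65, 131--210 (1987)
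\\[2mm] [LZ] Q. Lu, W. Zheng, \emph{Duality and nearby cycles over general bases}, Duke Math. J. 168, 3135--3213 (2019)
\\[2mm] [Sa1] S. Saito, \emph{Functional equations of $L$-functions of varieties over finite fields}, J. Fac. Sci. Univ. Tokyo 31, 287--296 (1984)
\\[2mm] [Sa2] T. Saito, \emph{$\varepsilon$-factor of a tamely ramified sheaf on a variety}, Invent. Math. 113, 389--417 (1993)
\\[2mm] [Se] J.-P. Serre, \emph{Zeta and $L$ functions}, in: Arithmetical Algebraic Geometry, 82--92, Harper and Row (1965)
\\[2mm] [SGA4$\tfrac12$] P. Deligne, \emph{Cohomologie \'etale}, Lecture Notes in Math. 569, Springer (1977)
\\[2mm] [SGA7] P. Deligne, N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer (1973)
\\[2mm] [St] R. Steinberg, \emph{Generators, relations and coverings of algebraic groups II}, J. Algebra 71, 527--543 (1981)
\\[2mm] [UYZ] N. Umezaki, E. Yang, Y. Zhao, \emph{Characteristic class and the $\varepsilon$-factor of an \'etale sheaf}, Trans. Amer. Math. Soc. 373, 6887--6927 (2020)
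\\[2mm] [Ve] B. Vertman, \emph{Gluing formula for refined analytic torsion}, arXiv:0808.0451 (2008)
\\[2mm] [Za] H. Zassenhaus, \emph{On the spinor norm}, Arch. Math. 13, 434--451 (1962)

\end{document}
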